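\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\mm}{\mathcal{M}}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Symplectic 4-Manifolds Not Related by Luttinger Surgeries]
{Symplectic 4-Manifolds of General Type\\ Not Related by Luttinger Surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auroux asked whether integral symplectic $4$-manifolds with the same
$c_1^2$, $c_2$, $c_1\cdot[\omega]$ and $[\omega]^2$ are always related by
Luttinger surgeries. We show that this fails even for diffeomorphic minimal
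surfaces of general type: two compact complex ball quotients are related by
Luttinger surgeries and deformations only if they are biholomorphic. We also
show that a Lagrangian torus in a negatively curved K\"ahler surface bounds an
embedded solid torus whenever it is not null-homotopic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the reach of the torus surgeries behind the constructions in
\cite{fs} and \cite{ep}. The symplectic homotopy rational elliptic surfaces
$E(1)_K$, for fibred knots $K$ of a given genus, differ by Dehn twists in the
monodromy of $K$. The non-isotopic symplectic tori that Etg\"u and Park found in
$E(1)_K$ differ by twists in a braid. Auroux, Donaldson and Katzarkov \cite{adk}
interpreted twisting of both kinds as Luttinger surgery along Lagrangian tori.
Auroux \cite{auroux} then asked whether this one operation accounts for all the
variety among symplectic $4$-manifolds: are any two closed integral symplectic
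$4$-manifolds with the same numbers
\begin{equation}\label{eq:numbers}
\big(c_1^2,\ c_2,\ c_1\cdot[\omega],\ [\omega]^2\big)
\end{equation}
related by a sequence of Luttinger surgeries?

Let us call two symplectic $4$-manifolds \emph{Luttinger equivalent} if they are
related by finitely many Luttinger surgeries, deformations of the symplectic form
and symplectomorphisms. We answer the question in the negative, even for this
coarser relation.

\begin{theorem}\label{theorem:main}
Two smooth compact quotients of the complex\/ $2$-ball, equipped with K\"ahler
forms, are Luttinger equivalent if and only if they are biholomorphic. In
particular, the\/ $100$ fake projective planes with\/ $[\omega]=-c_1$ all have the
numbers\/ $(9,3,-9,9)$, and no two of them are Luttinger equivalent.
\end{theorem}

The fake projective planes form $50$ complex conjugate pairs \cite{py,cs,kk}, and
the two members of a pair have the same underlying oriented smooth manifold.
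Theorem~\ref{theorem:main} comes from the following constraint on a whole
equivalence class.

\begin{theorem}\label{theorem:rigid}
Let $X$ be a closed K\"ahler surface of negative sectional curvature, and let $X'$
be Luttinger equivalent to $X$. Then there is a degree one map $f:X'\to X$ that
induces an isomorphism on homology and a surjection with perfect kernel on
fundamental groups, and satisfies $f^*c_1(X)=c_1(X')$ over\/ $\rr$.
\end{theorem}

Thus the symplectic reverse engineering of \cite{fps} can never turn a ball
quotient into a simply connected manifold, such as an exotic $\mathbb{CP}^2$,
whichever tori are used.

Luttinger \cite{luttinger} introduced his surgery in $\rr^4$, where it changes
nothing. Ho and Li \cite{hl} showed that it preserves minimality and Kodaira
dimension, and that it does not change a rational or ruled surface. The substance
of Auroux's question therefore lies with minimal manifolds that are neither
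rational nor ruled. We know of no earlier obstruction for minimal manifolds of
general type. In the smooth category, closed oriented $4$-manifolds with the same
Euler characteristic and signature are always related by torus surgeries
\cite{bs}.

It is elementary that every torus in a ball quotient is null-homologous. This
alone says little, since surgery on a null-homologous Lagrangian torus can change
the homology; the inverses of the surgeries in \cite{fps} do so. We shall
instead find a property of the cyclic covers that survives every surgery. The
main step, Theorem~\ref{theorem:solid}, fills a Lagrangian torus with a solid torus
of holomorphic disks. This idea is taken from the work of Dimitroglou Rizell,
Goodman and Ivrii \cite{dgi} on $\rr^4$, $\mathbb{CP}^2$ and $S^2\times S^2$.
C\^ot\'e \cite{cote} used disks of least area to unlink tori in $\rr^4$.

Section~\ref{sec:standard} introduces the property,
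Section~\ref{sec:disks} constructs the solid torus, and
Section~\ref{sec:surgery} proves the two theorems. In
Section~\ref{sec:generalization} we obtain examples of signature zero. Homology
has $\zz$ coefficients unless we say otherwise, and all almost complex structures
are compatible with the symplectic form.

\section{Luttinger Surgery and Standard 4-Manifolds}\label{sec:standard}

We begin by recalling the surgery in a form that suits us. A Lagrangian torus
$L\subset X$ has a neighbourhood $N=T^2\times B$, with coordinates
$q\in\rr^2/\zz^2$ and $p\in B\subset\rr^2$, in which $L=\{p=0\}$ and
\[
\omega=dq_1\wedge dp_1+dq_2\wedge dp_2 .
\]
Here $B$ is a small disk or square. For a cycle $x$ in $L$, we write $x^+$ for its
push-off to a constant value $p\neq0$.

Given $v\in\zz^2=H_1(L)$, choose a multivalued function $G$ on a collar of
$\partial B$ that increases by $\langle v,p\rangle$ after one turn. Then
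\begin{equation}\label{eq:gluing}
\psi(q,p)=(q+\nabla G(p),\,p)
\end{equation}
is a symplectomorphism of a collar of $\partial N$. \emph{Luttinger surgery with
vector $v$} cuts out $N$ and glues it back by $\psi$. It replaces the meridian
$\mu$ by $\mu+v^+$. Up to symplectomorphism, the result depends only on $L$ and
$v$ \cite[\S2]{adk}. (Two choices of $G$ differ by a function that extends over
$B$.) The surgery preserves the Euler characteristic $e$, and it is undone by
another Luttinger surgery.

Our model space is
\[
W=S^1\times\rr\times\cc,\qquad \omega_W=dt\wedge ds+\sigma ,
\]
where $(t,s,z)$ are the coordinates, $S^1=\rr/\zz$, and $\sigma$ is the usual
area form on $\cc$.

\begin{lemma}\label{lemma:filling}
Let $Q$ be a strong symplectic filling of a contact structure on
$S^1\times S^2$, with $e(Q)=0$. Then there is a symplectic embedding $Q\to W$
that is a homotopy equivalence.
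\end{lemma}

\begin{proof}
A fillable contact structure is tight, and $S^1\times S^2$ has only one tight
structure \cite{eliashberg}. It is supported by the open book with annulus page and
trivial monodromy. By Wendl's theorem on planar open books \cite{wendl}, each of
its strong fillings is deformation equivalent to a blow-up of the standard
$S^1\times B^3$. Since $e(Q)=0$, there are no blow-ups. Since
$H^2(Q,\partial Q;\rr)=0$, the deformation is one of Liouville domains. Hence the
completion of $Q$ is symplectomorphic to $W$ \cite[Chapter 11]{ce}.
\end{proof}

Suppose that a symplectic manifold $W'$ is obtained by modifying $W$ on a compact
set, and that $e(W')=0$. The lemma applies to the region bounded by any large round
$S^1\times S^2$. Thus $H_1(W')\cong\zz$, and $W'$ is exhausted by domains that
embed symplectically in $W$ by homotopy equivalences.

From now on, $\Gamma$ is a torsion-free group that does not contain $\zz^2$. Given
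a surjection $\rho:\pi_1(X)\to\Gamma$, let $\widehat X$ be the cover corresponding
to $\ker\rho$, and put $X_H=\widehat X/H$ for a subgroup $H\subset\Gamma$.

\begin{definition}\label{def:standard}
Let $X$ be a closed connected symplectic $4$-manifold. The pair $(X,\rho)$ is
\emph{standard} if the following hold.
\begin{itemize}
\item[(a)] $\widehat X$ has the homology of a point.
\item[(b)] For every infinite cyclic $H\subset\Gamma$, every compact subset of
$X_H$ has a neighbourhood with a symplectic embedding $\iota$ into $W$, such that
$\iota^*[dt]$ is the restriction of a generator of $H^1(X_H)\cong\zz$.
\end{itemize}
We call the embeddings in (b) \emph{admissible}.
\end{definition}

By (a), $\rho$ induces an isomorphism $H_*(X)\cong H_*(\Gamma)$, and each $X_H$ in
(b) has the homology of a circle. Every map of a sphere or a torus to $X$ lifts to
such an $X_H$, and so is null-homologous.

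The next lemma is a variant of McDuff's theorem \cite{mcduff} that a complete simply
connected K\"ahler manifold of nonpositive curvature is symplectomorphic to
$\rr^{2n}$.

\begin{lemma}\label{lemma:kahler}
If $X$ is a closed K\"ahler surface of negative sectional curvature and
$\Gamma=\pi_1(X)$, then $(X,\mathrm{id})$ is standard.
\end{lemma}

\begin{proof}
The universal cover is contractible, and $\Gamma$ is torsion-free and contains no
$\zz^2$. For $H\cong\zz$, the exponential map identifies $X_H$ with the normal
bundle $S^1\times\rr^3$ of its closed geodesic. Let $\varphi$ be the squared distance
to this geodesic. The Hessian of $\varphi$ is positive definite off the geodesic. On
the geodesic it is semidefinite with one-dimensional kernel. So $\varphi$ is
strictly plurisubharmonic and $X_H$ is Stein. As $H^2(X_H;\rr)=0$, we can write
$\omega=dd^c\varphi_0$.

Let $Q=\{\varphi\le R+2\}$, where the given compact set lies in $\{\varphi<R\}$.
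Choose a convex nondecreasing function $h$ that vanishes on $[0,R]$ and has constant
slope $C$ near $R+2$. Then $dd^c(\varphi_0+h\circ\varphi)$ is a K\"ahler form on $Q$,
equal to $\omega$ on $\{\varphi<R\}$. Near $\partial Q$, its Liouville field is that
of the potential $\varphi+\varphi_0/C$, which points outward for large $C$. Now
apply Lemma~\ref{lemma:filling}.
\end{proof}

\begin{lemma}\label{lemma:deform}
Let $\Gamma$ be the fundamental group of a closed negatively curved manifold $Y$.
A standard pair $(X,\rho)$ remains standard when its symplectic form is deformed.
\end{lemma}

\begin{proof}
As in \cite{gromov}, any closed $2$-form on $Y$ lifts to a form on $Y_H$ with a
bounded primitive. Indeed, integrate it along the normal geodesics that contract
$Y_H$ to its closed geodesic. Suppose that the curvature is at most $-\kappa^2$.
Along such a geodesic of length $d$, the perpendicular Jacobi fields $\xi$ that occur
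satisfy $|\xi|''\ge\kappa^2|\xi|$ and $|\xi|'(0)\ge0$. Hence
$|\xi(r)|\le|\xi(d)|\cosh(\kappa r)/\cosh(\kappa d)$, and
$\int_0^d|\xi|\le|\xi(d)|/\kappa$.

By (a), every closed $2$-form on $X$ is the sum of an exact form and the pullback of
a closed form under a smooth classifying map $X\to Y$. So for a path $\omega_\tau$ of
symplectic forms on $X$, the lifts of $d\omega_\tau/d\tau$ to $X_H$ have a smooth,
uniformly bounded family of primitives. The Moser vector field is then bounded in a
complete metric, and its flow identifies all the manifolds $(X_H,\omega_\tau)$.
\end{proof}

\section{Family of Holomorphic Disks on a Lagrangian Torus}\label{sec:disks}

In this section $(X,\rho)$ is standard, and $L\subset X$ is a Lagrangian torus for
which $H=\rho(\pi_1(L))$ is nontrivial. Then $H\cong\zz$. Choose
$N=\{|p|\le\varepsilon\}$ so that the $q_1$-circle $\gamma$ generates the kernel of
$\pi_1(L)\to H$. The torus lifts to a torus $L_H\subset X_H$, and there $\gamma$
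bounds a $2$-chain. Its symplectic area $a$ does not depend on the chain, because
$H_2(X_H)=0$.

If a loop $c$ in $N$ bounds a disk $\Delta$ in $X$, then $c$ is homotopic in $N$ to
$j\gamma$ for some integer $j$. Lifting to $X_H$ and using Stokes' theorem, we get
\begin{equation}\label{eq:area}
\int_\Delta\omega\;=\;ja-\oint_c(p_1\,dq_1+p_2\,dq_2).
\end{equation}
Let $\mm(J)$ be the space of unparametrized $J$-holomorphic disks
$u:(D,\partial D)\to(X,L)$ whose boundary represents $\gamma$.

\begin{lemma}\label{lemma:count}
We have $a\ne0$. Orient $\gamma$ so that $a>0$. Then for every $J$, the space
$\mm(J)$ is compact and its disks have Maslov index\/ $2$. If they are all regular,
their boundaries sweep out $L$ with odd degree.
\end{lemma}

\begin{proof}
Take an admissible embedding $\iota$ whose domain contains $L_H$ and the above
chain, and put $T=\iota(L_H)$. Then $\pi_2(W,T)\cong\zz$ is generated by a disk with
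boundary $\gamma$ and area $a$. Let $m$ be its Maslov index, an even number. On $W$ we
use almost complex structures that are standard at infinity.

A translation in $\cc$ displaces $T$, so $T$ bounds a nonconstant holomorphic disk for
every such structure \cite{chekanov}. Thus $a\ne0$. The class of a nonconstant
disk is a sum of classes of simple disks \cite{lazzarini}. So for a generic structure
there is a regular simple disk with boundary $j\gamma$, where $j>0$. Its moduli space
has dimension $jm-1\ge0$. Hence $m\ge2$ and $T$ is monotone.

The Floer homology of $T$ over $\zz/2$ is now defined, and it vanishes by
displaceability. It is computed from $H^*(T;\zz/2)$ by Oh's spectral sequence, whose
$r$-th differential has degree $1-rm$ \cite{oh,bc}. The unit can be killed only if
$m=2$ and the first differential $H^1\to H^0$ is nonzero. That differential is
$y\mapsto n\,y(\gamma)$, where $n$ is the mod $2$ degree with which the boundaries of
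the disks of Maslov index $2$ sweep out $T$ \cite{bc}. So $n=1$ for every regular
structure on $W$.

Given $J$ on $X$, its lift to $X_H$ has bounded geometry. By the monotonicity lemma,
there is an $R$ such that a holomorphic curve with boundary on $L_H$ needs area
greater than $a$ to reach distance $R$ from $L_H$. Choose $\iota$ to be defined near the
closed $R$-neighbourhood of $L_H$, and extend $\iota_*J$ from that neighbourhood to
$W$. This identifies $\mm(J)$ with the corresponding space of disks in $W$, which gives
the index and the degree. Finally, spheres have area zero and disks have area in
$a\zz$. So no bubbling occurs and $\mm(J)$ is compact.
\end{proof}

The interiors of these disks might meet $L$. We prevent this by an elementary
version of the neck stretching used in \cite{cm,dgi}. For $\lambda>0$ put
$P=\lambda p$, and let $J_\lambda$ be the complex structure on $N$ with holomorphic
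coordinates
\[
\zeta=q_1+iP_1,\qquad w=q_2+iP_2 \qquad(\text{with values in }\cc/\zz).
\]

\begin{lemma}\label{lemma:stretch}
Let $\lambda$ be sufficiently large, and let $J$ be any extension of $J_\lambda$ to
$X$. Then every $u\in\mm(J)$ satisfies $u^{-1}(L)=\partial D$, and $dq_1>0$ along its
boundary.
\end{lemma}

\begin{proof}
We first show that $u$ has very little area in the $w$ direction near $L$. For
$0<r\le\lambda\varepsilon$, let $A(r)$ and $E(r)$ be the integrals of $\lambda\omega$
and of $dq_2\wedge dP_2$ over $u^{-1}\{|P|\le r\}$. Thus $0\le E\le A\le\lambda a$.
Write $f=|P|\circ u$. For a regular value $r$, Stokes' theorem gives
\[
\frac{A(r)}{r}=\int_{f=r}d^cf=\int_{f=r}|\nabla f| .
\]
Since $|P|$ is plurisubharmonic, this is nondecreasing in $r$. It is therefore at most
$C:=a/\varepsilon$.

Each circle in $\{f=r\}$ bounds a disk in $D$, so it represents a multiple of $\gamma$.
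Hence $w$ lifts to a $\cc$-valued function on it. The isoperimetric and
Cauchy--Schwarz inequalities give
\[
4\pi E(r)\le\Big(\int_{f=r}|w'|\Big)^2
\le\int_{f=r}\frac{|w'|^2}{|\nabla f|}\,\int_{f=r}|\nabla f|\le C\,E'(r)
\]
for almost every $r$. Integrating, we obtain
\begin{equation}\label{eq:decay}
A(3)\le3C,\qquad E(3)\le\lambda a\,e^{-4\pi(\lambda\varepsilon-3)/C}.
\end{equation}

Now consider any sequence of disks $u_n$ with $\lambda_n\to\infty$. It suffices to
prove the conclusion along a subsequence. By Schwarz reflection, the image of $u_n$
together with its mirror image under $P\mapsto-P$ is a closed analytic curve in
$\{|P|<3\}$. These curves have bounded area. By Bishop's compactness theorem
\cite{chirka}, a subsequence converges to an analytic curve, both as sets and, with
multiplicities, as currents. By \eqref{eq:decay}, $w$ is constant on each irreducible
component of the limit. We can therefore choose $y\in(0,1)$ such that, for large $n$,
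the disk $u_n$ misses $\{|P_1|\le1,\ |P_2|=y\}$. It follows that
\[
\zeta:\ S_n=u_n^{-1}\{|P_1|<1,\ |P_2|<y\}\longrightarrow\{|\operatorname{Im}\zeta|<1\}
\]
is a proper holomorphic map to an annulus.

We have $\int_{S_n}|w'||\zeta'|\le(E(3)A(3))^{1/2}\to0$. By the coarea formula, $P_1$
has regular values $b_n\in(-1,-\frac12)$ such that the $w$-length of
$S_n\cap\{P_1=b_n\}$ tends to zero. This level set is a union of circles. Suppose that
$c$ is one of them. Then $q_1$ is strictly monotone along $c$, so $c$ represents
$j\gamma$ with $j\neq0$. By \eqref{eq:area}, the subdisk of $D$ bounded by $c$ has area
\[
ja-\frac{jb_n+o(1)}{\lambda_n}.
\]
For large $n$ this exceeds $a$ in absolute value, which is impossible. So the level
set is empty.

The restriction of $\zeta$ to $S_n\cap\{P_1<0\}$ is thus a proper holomorphic map to a
connected annulus that omits a value. Hence its domain is empty, and $P_1\ge0$ on $S_n$.
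By properness, the harmonic function $P_1$ does not vanish identically on any component
of $S_n$. The minimum principle shows that it vanishes only on $\partial D$. Hopf's
lemma and the Cauchy--Riemann equations then give $dq_1>0$ along $\partial D$.
\end{proof}

\begin{theorem}\label{theorem:solid}
The torus $L$ bounds an embedded solid torus $V\subset X$ that is fibred over the circle
by symplectic disks. In particular, this holds for every Lagrangian torus that is not
null-homotopic in a closed negatively curved K\"ahler surface.
\end{theorem}

\begin{proof}
Fix $\lambda$ as in Lemma~\ref{lemma:stretch}. The interior of each disk maps properly
to $X\setminus L$, and points near $\partial D$ are injective points. So the disks are
simple, and their self-intersections are isolated. Each disk leaves $N$, since
$\gamma$ is essential in $N$. Hence all disks are regular for a generic extension $J$
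of $J_\lambda$ \cite{ms}, and $\mm(J)$ is a finite union of circles.

Suppose that a disk has $k$ critical points, counted with multiplicity. They lie in the
interior, so its normal bundle has Maslov index $-2k$. The normal Cauchy--Riemann
operator is a quotient of a surjective operator, so its index $1-2k$ is nonnegative.
Thus the disk is immersed and its normal Maslov index is zero. A nonzero element of the
kernel of the normal operator is then nowhere zero, because all zeros count positively
\cite{hls}. So the evaluation map of the disk bundle over $\mm(J)$ is an immersion.

By Lemma~\ref{lemma:count}, the boundaries of the disks in some circle
$\mathcal C\subset\mm(J)$ sweep out $L$ with nonzero degree. A loop going once around
$\mathcal C$ therefore gives a nontrivial element of $H$. Let $\widehat{\mathcal C}$
be the space of all lifts to $\widehat X$ of disks in $\mathcal C$. Every component of
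$\widehat{\mathcal C}$ is then a line, along which the disks leave every compact set.

Consider the space of pairs of distinct elements of $\widehat{\mathcal C}$. The pairs
that intersect form a closed subset, and we claim that this subset is also open.
Intersections are isolated by unique continuation. Interior intersections persist by
positivity of intersections \cite{ms}. An interior point cannot meet a boundary point,
by Lemma~\ref{lemma:stretch}. Near a common boundary point, the two disks are graphs
$w=g_1(\zeta)$ and $w=g_2(\zeta)$ over a half-disk in $\{\operatorname{Im}\zeta\ge0\}$,
with $g_1,g_2$ real on the real axis. After Schwarz reflection, the zero of $g_1-g_2$
persists under perturbation. By symmetry, some perturbed zero lies in the closed upper
half-plane. This proves the claim.

Every component of the space of pairs contains a disjoint pair: move one disk along its
line, in a direction in which it never equals the other disk. Hence any two distinct
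elements of $\widehat{\mathcal C}$ are disjoint. Each of them is also embedded, since a
self-intersection would persist as an intersection with the neighbouring disks.

It follows that the disk bundle over $\mathcal C$ embeds in $X$. Its boundary is a
closed surface contained in $L$, and so equals $L$. The last assertion of the theorem
follows from Lemma~\ref{lemma:kahler}.
\end{proof}

\section{Non-Equivalence: Surgery in the Covers}\label{sec:surgery}

Our plan is to prove that Luttinger surgery takes standard pairs to standard pairs. We
first deal with the tori that Section~\ref{sec:disks} does not cover. For these we apply
Luttinger's original argument \cite{luttinger} in several covers.

\begin{lemma}\label{lemma:linking}
Let $(X,\rho)$ be standard, and let $L$ be a Lagrangian torus with $\rho(\pi_1(L))=1$.
Let $L_1\subset\widehat X$ be a lift of $L$, and let $M\subset\widehat X$ be the
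exterior of all the lifts. Then the push-off $L_1^+\to M$ is zero on $H_1$ and $H_2$.
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_r\subset W$ be disjoint Lagrangian tori on which $[dt]$ vanishes. Choose
$x_i\in H_1(T_i)$, and let $\Lambda_{ij}=\lk(x_i^+,T_j)$ be the linking numbers. Surgery
with the vectors $k_ix_i$ gives a manifold whose first homology is
$\zz\oplus\operatorname{coker}(I+\operatorname{diag}(k_i)\Lambda)$. By
Lemma~\ref{lemma:filling}, $\det(I+\operatorname{diag}(k_i)\Lambda)=\pm1$ for all
integers $k_i$. Taking $r=1$ and $r=2$, we find that
\begin{equation}\label{eq:minors}
\Lambda_{11}=0,\qquad\Lambda_{12}\Lambda_{21}=0 .
\end{equation}

Fix $x\in H_1(L_1)$, and put $\ell(g)=\lk(x^+,gL_1)$ for $g\in\Gamma$. This is the
intersection number of $gL_1$ with a $2$-chain in $\widehat X$ bounded by $x^+$, so
$\ell$ has finite support. Let $g\ne1$. Any compact subset of $\widehat X$ projects
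injectively to $X_{\langle g^n\rangle}$ for large $n$, and hence embeds in $W$. Applying
\eqref{eq:minors} to $L_1$ and $gL_1$ gives
\[
\ell(1)=0,\qquad \ell(g)\,\ell(g^{-1})=0 .
\]
Applying it to the image of $L_1$ in $X_{\langle g\rangle}$ gives
\[
\sum_{j\in\zz}\ell(g^j)=0 .
\]
Suppose that $\ell(g)\neq0$. Replace $g$ by its largest positive power for which
$\ell(g)$ and $\ell(g^{-1})$ are not both zero. These two numbers then have sum zero and
product zero, a contradiction. Hence $\ell=0$ for every $x$.

Since $\widehat X$ is acyclic, a class in $H_1(M)$ is determined by its linking numbers
with the tori $gL_1$. A class in $H_2(M)$ is determined by its linking numbers with the
curves on these tori. For cycles in $L_1^+$, all these numbers are values of the
functions $\ell$.
\end{proof}

\begin{theorem}\label{theorem:invariance}
Let $(X,\rho)$ be standard, and let $X'$ be obtained from $X$ by a Luttinger surgery.
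Then there is a surjection $\rho':\pi_1(X')\to\Gamma$ such that $(X',\rho')$ is standard.
The isomorphism $H_2(X')\cong H_2(\Gamma)\cong H_2(X)$ preserves the intersection form
and the values of $c_1$ and\/ $[\omega]$.
\end{theorem}

\begin{proof}
Let $L$ be the torus and $v$ the vector of the surgery.

\smallskip
\emph{Case 1: $\rho(\pi_1(L))=1$.} Since $\rho$ is trivial on $\partial N$, its
restriction to the exterior of $L$ extends to a surjection $\rho'$. The covers of $X'$
are obtained from those of $X$ by surgery on all lifts of $L$.

Consider the pairs $(\widehat X,M)$ and $(\widehat X',M)$. For both, the relative homology
in degree $j+2$ is $\bigoplus_gH_j(gL_1)$. For $\widehat X$, the connecting homomorphism
sends $y$ to $y\times\mu$, and it is an isomorphism onto $H_{j+1}(M)$. For $\widehat X'$,
it sends $y$ to $\psi_*(y\times\mu)$. This differs from $y\times\mu$ by a class carried by
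$gL_1^+$, which is zero by Lemma~\ref{lemma:linking}. So $\widehat X'$ is acyclic.

A compact subset of $X'_H$ meets only finitely many of the reglued pieces. Choose an
admissible embedding of an open subset of $X_H$ that contains the corresponding lifts of
$N$ and the rest of the compact set. Perform these finitely many surgeries in $W$. We get
a manifold $W'$ with $e(W')=0$ that contains a neighbourhood of our compact set. The class
$[dt]$ vanishes on the pieces removed, so it induces a generator of $H^1(W')$. On that
neighbourhood, this generator agrees with the generator of $H^1(X'_H)$. Now (b) follows
from Lemma~\ref{lemma:filling}.

\smallskip
\emph{Case 2: $\rho(\pi_1(L))\neq1$.} We first put a neighbourhood of the solid torus $V$
of Theorem~\ref{theorem:solid} into normal form. Let $D_a\subset\cc$ be the round disk of
area $a$, and let $D^+$ be a slightly larger one. Extend $V$ a little beyond $L$. By
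Moser's argument on the fibres, we can identify the extension with $S^1\times D^+$ so
that $V=S^1\times D_a$ and $\omega$ restricts to $\sigma+dt\wedge dF$ for a function
$F(t,z)$. As $L$ is Lagrangian, we may take $F=0$ on $S^1\times\partial D_a$.

The neighbourhood theorem for hypersurfaces identifies a neighbourhood of $V$ with a
neighbourhood of the graph $\{s=F,\ z\in D_a\}$ in $W$. Cutting $F$ off near
$\partial D_a$ moves this graph by a $C^0$-small amount. So we may assume that $F$ is
supported in $S^1\times\operatorname{int}D_a$. For small $\varepsilon$ and $D^+$ close
to $D_a$, we regard
\[
U=\{|s-F|\le\varepsilon,\ z\in D^+\}\cong S^1\times B^3
\]
as a subset of $X$.

Let $\phi_t$ be the Hamiltonian isotopy of $F$. The symplectomorphism
$(t,s,z)\mapsto(t,\,s+F(t,\phi_tz),\,\phi_tz)$ identifies the universal cover
$\pi:\widetilde U\to U$ with
\[
\widetilde U=\rr\times[-\varepsilon,\varepsilon]\times D^+,\qquad dt\wedge ds+\sigma .
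\]
The deck group is generated by $\tau(t,s,z)=(t+1,s,\phi_1^{-1}z)$.

We perform the surgery in the coordinates
\[
q_1=\frac{\arg z}{2\pi},\qquad p_1=a-\pi|z|^2,\qquad q_2=t,\qquad p_2=s,
\]
and write $v=(m,n)$. Take $B=[-r,r]^2$, where $r<\varepsilon$ is so small that $F$ is
supported in $\{p_1>r\}$. Take the collar to be the complement of
$[-\frac r2,\frac r2]^2$ in $B$. Let $\Sigma\subset U$ be the slab
$\{|s|\le\frac r4,\ p_1>\frac r2\}$, in the coordinates of $\widetilde U$. On the part of
the collar inside $\Sigma$, choose
\[
G=\chi(s)(mp_1+ns),
\]
where $\chi=0$ near $-\frac r4$ and $\chi=1$ near $\frac r4$. Continue $G$ linearly over
the rest of the collar. Then $\psi$ is the identity outside $\Sigma$. Inside $\Sigma$ it
is given by
\[
\Theta_1(t,s,z)=\big(t+\partial G/\partial s,\ s,\ e^{2\pi im\chi(s)}z\big),
\]
a formula that makes sense for all $z$.

Let $U'$ be the result of the surgery on $U$. In the smooth product coordinates
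$(t,s-F,z)$ that $U$ inherits from $W$, the formula for $\Theta_1$ extends $\psi$ to a
diffeomorphism of the exterior of $L$ that is the identity near $\partial U$. Hence there
is a diffeomorphism $X'\to X$ equal to the identity outside $U'$. We use it to define
$\rho'$, and then (a) holds.

This diffeomorphism need not be symplectic, but we can do better on $\widetilde U$. There
$\Theta_1$ is a symplectomorphism of the lifted slab $\widetilde\Sigma$. Choose a
Hamiltonian isotopy $f_s$ of the disk, $|s|\le\frac r4$, from the identity to
$\phi_1^{-n}$. We take it to be supported in $\{p_1>r\}$ and stationary near both ends.
Its suspension is a symplectomorphism
\[
\Theta_2(t,s,z)=(t+k_s(z),\ s,\ f_s(z))
\]
of $\widetilde\Sigma$, where $k_s$ is, up to sign, the Hamiltonian of the isotopy composed
with $f_s$. The composition $\Theta=\Theta_1\Theta_2$ is the identity near
$s=-\frac r4$, equals $\tau^n$ near $s=\frac r4$, and lifts $\psi$ where $p_1\le r$.

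Define $\widetilde U\to U'$ to be $\pi\circ\Theta$ on $\widetilde\Sigma$, and $\pi$ on the
rest of the lifted exterior. On the lift of $N$, define it to be the projection to the
reglued copy of $N$. These definitions agree on overlaps and give a symplectic covering
map. Thus the universal covers of $U$ and $U'$ are symplectomorphic by a map that is the
identity near the boundary.

Each component of the preimage of $U$ in $X_H$ is either a universal cover or a finite
cover of $U$. So we may identify $X'_H$ with $X_H$ in such a way that the two symplectic
forms differ only in the compact components. A given compact set meets finitely many of
these. Choose an admissible embedding of a set containing them and the compact set, and
make the same finitely many changes to the form on $W$. Lemma~\ref{lemma:filling} again
gives (b).

\smallskip
Finally, every class in $H_2(X)$ is represented outside the modified region. In Case 1
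this is because $L$ is null-homologous, and in Case 2 because $U$ is a neighbourhood of a
circle. Outside that region the two manifolds have the same symplectic form and the same
homomorphism to $\Gamma$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rigid}]
Let $\Gamma=\pi_1(X)$. By Lemmas~\ref{lemma:kahler} and~\ref{lemma:deform},
Theorem~\ref{theorem:invariance} and induction, $(X',\rho')$ is standard for some $\rho'$.
As $X$ is aspherical, $\rho'$ is induced by a map $f:X'\to X$. Since $\widehat X'$ is
acyclic, $\ker\rho'$ is perfect and $f_*$ is an isomorphism on homology. Every step
preserves the values of $c_1$ and the intersection form on $H_2(\Gamma)$. Hence
$f^*c_1(X)=c_1(X')$ over $\rr$, and $f$ has degree $+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Any two K\"ahler forms on a complex surface are joined by a segment of K\"ahler forms,
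which proves one direction.

Conversely, let $X$ and $X'$ be Luttinger equivalent ball quotients. After a deformation,
both carry their complex hyperbolic metrics. Theorem~\ref{theorem:rigid} gives
surjections between their fundamental groups in both directions. Finitely generated
linear groups are Hopfian, so these surjections are isomorphisms. Thus $f:X'\to X$ is a
homotopy equivalence. By Mostow rigidity it is homotopic to an isometry, which is
holomorphic or antiholomorphic. In the latter case $f^*c_1(X)=-c_1(X')$. This contradicts
Theorem~\ref{theorem:rigid}, because $c_1^2>0$.
\end{proof}

\section{Generalization to Surface Bundles}\label{sec:generalization}

Theorem~\ref{theorem:invariance} uses neither curvature nor a complex structure, so the
phenomenon is not confined to K\"ahler surfaces or to the line $c_1^2=3c_2$. Call a
surface bundle over a surface \emph{atoroidal} if its fibre and base have genus at least
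two and its fundamental group contains no $\zz^2$. Such bundles were constructed by Kent
and Leininger \cite{kl}, and infinitely many of them have signature zero \cite{lmr}.

\begin{proposition}\label{prop:bundle}
Let $X$ be an atoroidal surface bundle, with a symplectic form that is positive on the
fibres. Then $(X,\mathrm{id})$ is standard. If $X$ has signature zero, then $X$ and the
product of its fibre and base carry integral symplectic forms that have the same numbers
\eqref{eq:numbers} and are not related by Luttinger surgeries.
\end{proposition}

\begin{proof}
Condition (a) holds because $X$ is aspherical. For $H\cong\zz$, the cover $X_H$ fibres
over $C\times\rr$. Either $C=\rr$ and the fibres are annuli, or $C=S^1$ and the fibres are
planes. All ends of the fibres have infinite area, so the fibres are symplectomorphic to
$S^1\times\rr$ or to $\cc$.

Let $t$ be the coordinate on $C$, and let $Y$ be the preimage of $C\times\{0\}$. The
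orbits of the vector field $\omega$-dual to $dt$ are the horizontal lifts of the lines
$\{t\}\times\rr$. Parallel transport is complete because the fibres of $X$ are compact, so
each orbit meets $Y$ exactly once. The flow time $s$ therefore embeds $X_H$ in
$(Y\times\rr,\ \omega|_Y+dt\wedge ds)$ by a homotopy equivalence.

If $C=\rr$, parallel transport along $C$ identifies this target with $W$. If $C=S^1$, the
monodromy is a symplectomorphism of $\cc$, and hence is symplectically isotopic to the
identity. So $Y=S^1\times\cc$ with $\omega|_Y=\sigma+dt\wedge dF$, and the substitution
$s\mapsto s+F$ identifies the target with $W$. This proves (b).

Now let $X$ have signature zero, fibre genus $g$ and base genus $h$. Let $\kappa$ be the
Euler class of the vertical cotangent bundle, and let $\Phi$ be dual to a fibre. For a
large integer $n$, Thurston's construction gives a symplectic form in the class
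$\kappa+n\Phi$, with $-c_1=\kappa+(2h-2)\Phi$. We have $\kappa\cdot\Phi=2g-2$, and
$\kappa^2$ is three times the signature. So the numbers \eqref{eq:numbers} agree with
those of the corresponding form on the product. But the product contains a homologically
essential torus, so it is not standard for any $\rho$. Theorem~\ref{theorem:invariance}
completes the proof.
\end{proof}

Several other familiar operations are unavailable throughout these equivalence classes.

\begin{corollary}
Let $X'$ be obtained by Luttinger surgeries from a closed negatively curved K\"ahler
surface, or from a bundle as in Proposition~\ref{prop:bundle}. Then $X'$ contains no
symplectic sphere, no symplectic torus and no Lagrangian Klein bottle.
\end{corollary}

\begin{proof}
Spheres and tori in a standard manifold are null-homologous. The image in $\Gamma$ of the
group of a Klein bottle is torsion-free and virtually cyclic, hence cyclic. A Lagrangian
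Klein bottle would thus lift to some $X'_H$. It would then embed as a Lagrangian in $W$,
and so in $\rr^4$. This is impossible by Shevchishin's theorem \cite{shevchishin}.
\end{proof}

Our argument leaves two questions open. First, in Case 2 of
Theorem~\ref{theorem:invariance} the surgery preserves the diffeomorphism type, but we
have not proved this in Case 1. In particular, we do not know that the perfect kernel in
Theorem~\ref{theorem:rigid} is always trivial. Second, the method needs an infinite
fundamental group, and it does not decide Auroux's question for a pair of simply
connected minimal manifolds.

\end{document}
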